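# The rank of a finite semigroup, and Mann's conjecture on Möbius functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give exact formulae for the rank of every finite semigroup and for the idempotent rank of every finite idempotent-generated semigroup. We show that both can be computed from the multiplication table in polynomial time. The algorithm rests on a uniform polynomial bound for the Möbius function of the subgroup lattice of a finite almost simple group. By a reduction of Lucchini, this bound also proves Mann's conjecture on positively finitely generated profinite groups.

## 1. Introduction

### Previous results

The *rank* of a semigroup is the least size of a generating set. The *idempotent rank* is the least size of a generating set of idempotents.

Dolinka, Đurđev, East, Honyam, Sangkhanan, Sanwong and Sommanee [D+] studied these invariants for a sandwich semigroup $S_{ij}^a$ and for its regular and idempotent-generated subsemigroups. For the two subsemigroups they obtained lower bounds, which are sharp under a hypothesis called MI-domination. For $S_{ij}^a$ they obtained only a lower bound. Exact values are known in particular categories, such as the Brauer category [DDE].

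The best general formula, due to Gray and Ruškuc [GR, Gr], covers Rees matrix semigroups. For other finite semigroups it gives a lower bound.

Lucchini and Thakkar [LT] showed that a minimum generating set of a *group* can be found from its table in polynomial time. The corresponding problem for semigroups is posed in [CGLW] and described as wide open in [FSTW].

We solve the finite rank problem in general. Doing so leads to a question in group theory. Write $\mu(H,G)$ for the Möbius function of the lattice of (open) subgroups of $G$. A profinite group is *positively finitely generated* (PFG) if, for some $k$, it is generated by $k$ random elements with positive probability. Mann [M1, M2] conjectured that in a PFG group both $|\mu(H,G)|$ and the number of subgroups $H$ of a given index with $\mu(H,G)\ne0$ are polynomially bounded in the index.

Lucchini [Lu] proved that Mann's conjecture holds if these two bounds hold, with absolute exponents, for all finite almost simple groups. Colombo and Lucchini [CL] proved the bounds for alternating and symmetric groups. For groups of Lie type they were known only in some families of small rank. See [DG] for partial results on $\mathrm{PGL}_n(q)$.

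### New results

A *source* of a digraph is a strong component that no arc enters, and a *sink* is one that no arc leaves. A component may be both.

Suppose the arcs are labelled by elements of a group. The label of a walk is the product of its arc labels, inverted on arcs traversed backwards. The *group* of a connected component consists of the labels of closed undirected walks at a base vertex.

Let $J$ be a $\mathscr J$-class of a finite semigroup $S$. Let $A_J$ be the set of elements strictly $\mathscr J$-above $J$, and put $U_J=\langle A_J\rangle$. These sets may be empty.

If $J$ is not regular, let $\Delta_J$ be the digraph on $J$ with arcs $x\to ux$ and $x\to xu$ for $u\in A_J$, whenever the product lies in $J$.

If $J$ is regular, choose Rees coordinates $J=I\times G\times\Lambda$ with sandwich matrix $(p_{\lambda i})$. Call the elements of $I$ *rows* and those of $\Lambda$ *columns*. Let $\Gamma_J$ be the $G$-labelled digraph on $I\sqcup\Lambda$ with the following arcs:

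- a *sandwich arc* $\lambda\to i$ labelled $p_{\lambda i}$, whenever $p_{\lambda i}\neq0$;
- $i\to\lambda$ labelled $g$, whenever $(i,g,\lambda)\in U_J$;
- $\lambda\to\lambda'$ labelled $h$, whenever some $u\in A_J$ satisfies $(i,g,\lambda)u=(i,gh,\lambda')$ for all $i,g$;
- $i'\to i$ labelled $h$, whenever some $u\in A_J$ satisfies $u(i,g,\lambda)=(i',hg,\lambda)$ for all $g,\lambda$.

Suppose $\Gamma_J$ has $s_J$ sources, $t_J$ sinks, and $\nu$ connected components, with groups $H_1,\dots,H_\nu$. Let $\sigma$ be the least $d\ge0$ such that

$$G=\langle H_1^{g_1},\dots,H_\nu^{g_\nu},x_1,\dots,x_d\rangle \tag{1}$$

for some $g_i,x_j\in G$. Put $\kappa_J=\nu-1+\sigma$.

**Theorem A.** *Let $S$ be a finite semigroup.*

1. *We have $\operatorname{rank}(S)=\sum_J\rho(J)$, where $\rho(J)=0$ if $J\subseteq U_J$, and otherwise*

$$\rho(J)=\begin{cases}\max(s_J,t_J,\kappa_J)&\text{if $J$ is regular,}\\ \#\{\text{sources of $\Delta_J$ disjoint from $U_J$}\}&\text{if $J$ is not regular.}\end{cases}$$

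2. *If $S$ is idempotent-generated, its idempotent rank is $\sum_{J\text{ regular}}\tau(J)$. Here $\tau(J)$ is the largest number of directed cuts of $\Gamma_J$ no two of which share a sandwich arc.*

A *directed cut* is the set of arcs entering a nonempty proper vertex set that no arc leaves.

**Theorem B.** *There is a deterministic polynomial-time algorithm that finds a minimum generating set of a finite semigroup from its multiplication table. It also finds a minimum generating set of idempotents when one exists.*

**Theorem C.** *There is an absolute constant $c$ such that, for every finite almost simple group $X$ and every $m\ge1$,*

$$\sum_{|X:H|\le m}|\mu(H,X)|\le m^c.$$

Lucchini's reduction turns Theorem C into the following statement.

**Corollary D (Mann's conjecture).** *In a PFG group $G$, both $|\mu(H,G)|$ and the number of open subgroups $H$ of a given index with $\mu(H,G)\ne0$ are polynomially bounded in the index. Hence $\sum_H\mu(H,G)|G:H|^{-s}$ converges absolutely in a right half-plane.*

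Theorem A applies to all three semigroups of [D+] whenever the hom-set is finite. Corollary 2.2 gives the formula that replaces MI-domination. Theorems B and C depend, through the results we cite, on the classification of finite simple groups. We do not compute their exponents.

Logarithms are to base 2, and implied constants are absolute.

## 2. The rank formula

Every factor of an element of $J$ lies in $A_J\cup J$. By downward induction on the $\mathscr J$-order, a set $X$ generates $S$ if and only if $J\subseteq\langle A_J\cup(X\cap J)\rangle$ for every $J$. It therefore suffices to find, for each $J$, a smallest $Y\subseteq J$ with $J\subseteq\langle A_J\cup Y\rangle$.

Suppose $J$ is not regular. A product with two factors in $J$ then lies outside $J$. So $\langle A_J\cup Y\rangle\cap J$ consists of $U_J\cap J$ and the vertices reachable from $Y$ in $\Delta_J$. No arc leaves $U_J\cap J$. Hence $Y$ works exactly when it meets every source disjoint from $U_J$.

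Now let $J$ be regular and write $\Gamma=\Gamma_J$. Form $\Gamma+Y$ by adding an arc $i\to\lambda$ labelled $g$ for each $(i,g,\lambda)\in Y$. Encoding products by walks goes back to Graham [Gm], and related digraphs appear in [DMW].

**Lemma 2.1.** *We have $J\subseteq\langle A_J\cup Y\rangle$ if and only if $\Gamma+Y$ is strongly connected and has group $G$.*

*Proof.* Let $x=(i,g,\lambda)$ and $u\in A_J$, and suppose $xu\in J$. By stability, $xu=(i,gh,\lambda')$ for some $h,\lambda'$. Every element of column $\lambda$ has the form $zx$ with $z\in J$, so $u$ gives an arc $\lambda\to\lambda'$ labelled $h$. The dual statement holds for $ux$.

We claim that $(i,g,\lambda)\in\langle A_J\cup Y\rangle$ exactly when some directed walk from $i$ to $\lambda$ in $\Gamma+Y$ has label $g$.

A product in $J$ with no factor in $Y$ lies in $U_J$ and gives a single arc. Any other product in $J$ splits into blocks, each containing one factor from $Y$. Each block lies in $J$ and gives a walk by the first paragraph. Sandwich arcs join these walks.

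Conversely, cut a directed walk from $I$ to $\Lambda$ at its sandwich arcs. Each piece consists of arcs within $I$, one arc from $I$ to $\Lambda$, and arcs within $\Lambda$. It therefore represents an element of $\langle A_J\cup Y\rangle\cap J$. Multiplying these elements proves the claim.

Every column has a sandwich arc leaving it, and every row has one entering it. So all triples $(i,g,\lambda)$ occur exactly when $\Gamma+Y$ is strongly connected and the closed directed walks at a vertex realise all of $G$.

In a strongly connected digraph, closed directed and undirected walks have the same labels. Indeed, a backward arc can be replaced by going $|G|$ times round a directed cycle through it, omitting one traversal of that arc. ∎

**Proof of Theorem A(1).** Assume $J\not\subseteq U_J$, and write $s=s_J$ and $t=t_J$.

Suppose $\Gamma+Y$ is connected. Extend spanning trees of the components of $\Gamma$ to a spanning tree of $\Gamma+Y$, using $\nu-1$ arcs of $Y$. Let $g_i$ be the label of the tree path from the $i$th base vertex to the first. The group of $\Gamma+Y$ is generated by the $H_i^{g_i}$ and one element $x_j$ for each remaining arc of $Y$. As the labels on $Y$ vary, the tuple $(g_2,\dots,g_\nu,x_1,x_2,\dots)$ takes every value.

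Thus a set $Y$ that works has $|Y|\ge\kappa_J$. If $\Gamma$ is not strongly connected, $Y$ must contain an arc entering each source and an arc leaving each sink. If $\Gamma$ is strongly connected, then $s=t=1\le|Y|$. This proves the lower bound.

For the upper bound, $\max(s,t)$ arcs from sinks to sources suffice to make $\Gamma$ strongly connected, by a theorem of Eswaran and Tarjan [ET]. Here is a proof. If some source does not reach some sink, add an arc from that sink to that source. This lowers both $s$ and $t$ by one. Once every source reaches every sink, add $\max(s,t)$ arcs that together meet all sinks and all sources.

Every sink contains a row and every source contains a column, so these arcs can all be taken from $I$ to $\Lambda$. Add further arcs from $I$ to $\Lambda$ until there are $\max(s,t,\kappa_J)$ in total. We may assume $g_1=1$ in (1). By the calculation above, the new arcs can then be labelled so that the group is $G$. ∎

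**Proof of Theorem A(2).** We have $J\subseteq\langle A_J\cup E(J)\rangle$ for every $J$, where $E(J)$ is the set of idempotents in $J$. In particular, nonregular classes need no generators.

The idempotents $(i,p_{\lambda i}^{-1},\lambda)$ correspond to the reverses of the sandwich arcs. Adding them changes neither the connected components nor their groups. By Lemma 2.1, $\Gamma$ is therefore connected with group $G$, and every directed cut contains a sandwich arc. A set $Y\subseteq E(J)$ works exactly when the corresponding sandwich arcs meet every directed cut.

We use the weighted Lucchesi–Younger theorem [S, Chapter 55]. In a connected digraph with nonnegative integer arc lengths, the least length of an arc set meeting all directed cuts equals the largest size of a family of directed cuts using each arc at most as often as its length. An optimal arc set can be found in polynomial time.

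Give sandwich arcs length 1 and all other arcs length $|J|+1$. There are at most $|J|$ sandwich arcs, and they meet all directed cuts. So an optimal set uses only sandwich arcs, and the constraints on the other arcs are vacuous. ∎

### Sandwich semigroups without MI-domination

Let $S_{ij}$ be a finite hom-set of a category, and let $a\in S_{ji}$. The sandwich semigroup $S_{ij}^a$ is $S_{ij}$ with the product $x\star y=xay$. Assume that $a$ and all elements of $aS_{ij}a$ are regular.

By [D+, Section 2], $P=\operatorname{Reg}(S_{ij}^a)$ is a regular semigroup, and $x\mapsto\bar x=axa$ is an epimorphism onto a monoid $W$. This map induces an isomorphism $J\mapsto\bar J$ of the posets of $\mathscr J$-classes, and maps each $\mathscr H$-class bijectively onto an $\mathscr H$-class.

Call a row of $J$ *exposed* if it is not $\mathscr R$-below any element of $A_J$. Let $t^*$ be the number of exposed rows, plus the number of sinks of $\Gamma_{\bar J}$ containing no image of an exposed row. Define exposed columns and $s^*$ dually, using sources.

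**Corollary 2.2.** *We have $\operatorname{rank}(P)=\sum_J\rho(J)$, where $\rho(J)=\rho(\bar J)$ if $J$ has no exposed row or column, and $\rho(J)=\max(s^*,t^*,\kappa_{\bar J})$ otherwise.*

*Proof.* Lift Rees coordinates from $\bar J$, so that $(i,g,\lambda)\mapsto(\bar\imath,g,\bar\lambda)$ and $p_{\lambda i}=p_{\bar\lambda\bar\imath}$. The induced map $\Gamma_J\to\Gamma_{\bar J}$ preserves labels and is onto on vertices and arcs. Two vertices in one fibre are joined by an undirected walk of two sandwich arcs with label 1. So the components and their groups correspond, and $\kappa_J=\kappa_{\bar J}$.

An exposed row has no outgoing arc, so it is a sink. If row $i$ is not exposed, some idempotent $e\in A_J$ fixes it on the left. A product $e\star x\star f$ depends on $x$ only through $\bar x$. Taking $f$ to be an idempotent in column $\lambda$ gives $e\star(i',g,\lambda)=(i,g,\lambda)$ for every $i'$ in the fibre of $i$. Thus $i$ has an arc to every row of its fibre. Also, every arc leaving $\bar\lambda$ lifts to an arc leaving any given column above $\bar\lambda$.

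Consequently, a sink other than an exposed row maps onto a sink of $\Gamma_{\bar J}$ and contains every row above that sink. Conversely, if a sink of $\Gamma_{\bar J}$ has no exposed row above it, its preimage contains exactly one sink. Hence $t_J=t^*$, and dually $s_J=s^*$.

If something is exposed, then $J\not\subseteq U_J$. Otherwise all fibres are strongly connected, and Lemma 2.1 shows that $J\subseteq U_J$ exactly when $\bar J\subseteq U_{\bar J}$. Apply Theorem A. ∎

Under MI-domination only the top class has exposed rows or columns, and we recover the finite case of the formula in [D+, Section 3].

## 3. Chains of irreducible linear groups

Let $V=\mathbb F_q^n$ with $q=p^f$, and let $Z$ be the group of scalars. We show that $\Gamma\mathrm L(V)$ has only $q^{O(n^2)}$ chains of irreducible subgroups containing $Z$. We use the following published results.

**(F1)** (Aschbacher [A], Liebeck [Li]; see also [KL].) Every $K\le\mathrm{GL}(V)$ satisfies at least one of the following.

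- (i) $K$ is reducible.
- (ii) $K$ permutes the summands of a decomposition of $V$ into $t\ge2$ subspaces of equal dimension.
- (iii) $K\le \mathrm{GL}_{n/e}(q^e).e$ for some $e\ge2$.
- (iv) $K\le\mathrm{GL}(V_1)\otimes\mathrm{GL}(V_2)$, where $V=V_1\otimes V_2$ and $2\le\dim V_1\le\dim V_2$.
- (v) $|K|\le q^{c_0n}$, where $c_0$ is an absolute constant.
- (vi) $K/(K\cap Z)$ embeds in $\mathrm{Sym}(n+2)$.
- (vii) $K$ has a normal quasisimple classical subgroup $\Omega$, in its natural $n$-dimensional representation over a subfield $\mathbb F_{q_0}$. The group $K/(K\cap Z)$ is almost simple, and its socle, the image of $\Omega$, has index at most $8q_0$.

This form follows by applying the cited theorems to a minimal such classical group normalised by $K$. Bounded dimensions, extraspecial normalisers and tensor-induced groups fall under (v).

**(F2)** (Kovács–Robinson [KR].) A completely reducible subgroup of $\mathrm{GL}(V)$ can be generated by at most $3n/2$ elements.

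**(F3)** (Collins [C].) If $K\le\mathrm{GL}(V)$ and $O_p(K)=1$, then the generalised Fitting subgroup $F^*(K)$ has index at most $(\max(n,71)+2)!$.

**(F4)** (Pyber; see [Lb].) There is an absolute constant $b$ such that a finite group has at most $m^b$ core-free maximal subgroups of index $m$.

**(F5)** (Praeger–Saxl [PS].) A primitive group of degree $t$ not containing $\mathrm{Alt}(t)$ has order less than $4^t$.

Let $a(K)$ be the product of the orders of the abelian composition factors of $K$. If $M\le K$, intersecting $M$ with a composition series of $K$ gives $|M|/a(M)\le|K|/a(K)$. Hence $a(K)/a(M)\le|K:M|$.

Define the *weight* of a step $K>M$ by

$$w(K,M)=1+\max\Bigl(0,\ \log\frac{a(K)}{a(M)}\Bigr),$$

and put $w(K,K)=0$. The weight of a chain $K_0\ge\dots\ge K_\ell$ is the sum of the weights of its steps. It is at most $2\log|K_0:K_\ell|$.

The function $a$ is multiplicative in extensions. So if $N\trianglelefteq K_0$, the weight of $(K_i)$ is at most the sum of the weights of $(K_i\cap N)$ and $(K_iN/N)$. We call this *splitting along $N$*.

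**Lemma 3.1.**

1. *A chain in $\mathrm{Sym}(t)$ has weight at most $20t$.*
2. *A chain of completely reducible subgroups of $\mathrm{GL}_n(q)$ has weight $O(n\log q)$.*

*Proof.* (1) The weight is zero for $t=1$. For $t\ge2$ we prove the bound $10(2t-3)$ by induction. The order bound suffices for $t\le4$.

Let $t\ge5$. Steps starting at $\mathrm{Sym}(t)$ or $\mathrm{Alt}(t)$ contribute at most 4 in total. So it suffices to prove the bound $10(2t-5)$ when $K_0$ does not contain $\mathrm{Alt}(t)$.

If $K_0$ is intransitive, split along the kernel on an orbit and use induction. If it is imprimitive with $u$ blocks of size $v$, repeated splitting gives

$$10u(2v-3)+10(2u-3)=10(2t-u-3)\le10(2t-5).$$

If it is primitive, (F5) gives the bound $4t$.

(2) Fix a large constant $c$. We prove the bound $c(2n-1)\log q$ by induction on $n$, for all $q$. Normal subgroups of completely reducible groups are completely reducible, by Clifford's theorem.

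First suppose that $K_0$ satisfies one of (i)–(vi). We obtain the following bounds.

- (i) Write $V=V_1\oplus V_2$ and split along the kernel on $V_1$. The weight is at most $c(2n-2)\log q$.
- (ii) Split along the kernel of the permutation action, and then repeatedly as in (i). The weight is at most $c(2n-t)\log q+20t$.
- (iii) Split along $K_0\cap\mathrm{GL}_{n/e}(q^e)$. Complete reducibility over $\mathbb F_q$ implies it over $\mathbb F_{q^e}$, since $V$ is a quotient of $V\otimes_{\mathbb F_q}\mathbb F_{q^e}$. The weight is at most $c(2n-e)\log q+2\log e$.
- (iv) Split along $K_0\cap(1\otimes\mathrm{GL}(V_2))$. The intersections are completely reducible on $V_2$. The quotient embeds in $\mathrm{PGL}(V_1)$, which has order at most $q^n$. The weight is at most $c(n-1)\log q+2n\log q$.
- (v) The weight is at most $2c_0n\log q$.
- (vi) The weight is at most $2\log q+20(n+2)$.

For large $c$, each bound is at most $c(2n-\frac32)\log q$. Case (v) includes $n=1$.

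In general, consider the longest initial segment of the chain whose members satisfy none of (i)–(vi). It suffices to show that the steps starting in this segment have total weight $O(\log q)$, independently of $c$.

Split these steps along $K_0\cap Z$. The scalars contribute at most $2\log q$. Let $\Omega_i$ and $\mathbb F_{q_i}$ belong to $K_i$ as in (vii). The groups $\Omega_i$ descend, because $\Omega_i$ is the last term of the derived series of $K_i$. The fields descend too, because $\mathbb F_{q_i}$ consists of the scalars in the $\mathbb F_p$-span of $\Omega_i$.

Modulo scalars, the steps between groups with the same $\Omega_i$ contribute at most $2\log(8q_i)$. The step leaving these groups contributes at most $1+\log(8q_i)$. For each field there are at most six possible orders of $\Omega_i$. The distinct fields form a tower, so the logarithms of their orders sum to at most $2\log q$. The total is $O(\log q)$. ∎

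For the rest of this section, subgroups of $\Gamma\mathrm L(V)$ called irreducible or homogeneous are required to contain $Z$. For such a group $K$, the invariant subspaces are exactly the $\mathbb F_pK$-submodules. We call $K$ *homogeneous* if $V$ is a direct sum of isomorphic irreducible $\mathbb F_pK$-modules.

**Lemma 3.2.** *Let $K\le\Gamma\mathrm L(V)$ be irreducible. Its maximal subgroups $M$ of index $m$ fall into two classes. The first has $O(n^2m^{3n/2+1})$ members, all with $a(K)/a(M)=m$. The second has $O(n^4m^b)$ members.*

*Proof.* The group $K^0=K\cap\mathrm{GL}(V)$ and its Fitting subgroup $R$ are completely reducible. By (F2), $R$ needs at most $3n/2$ generators and $K$ needs at most $3n/2+1$. Fix a chief series of $K$ through

$$1\le\Phi(R)\le R\le F^*(K^0)\le K^0\le K.$$

Its factors satisfy the following.

- Those within $\Phi(R)$ are not complemented.
- Within $R/\Phi(R)$ there are at most $3n/2$ for each prime.
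- Within $F^*(K^0)/R$ there are at most $n$. Indeed, an absolutely irreducible constituent on which $j$ quasisimple components act nontrivially has dimension at least $2^j$.
- Within $K^0/F^*(K^0)$ there are $O(n^2)$, by (F3).
- The cyclic group $K/K^0$ has at most one complemented factor for each prime.

So there are $O(n^2)$ nonabelian factors, and $O(n^2)$ complemented abelian factors of each order.

Given $M$, take the factor $A/B$ with $B\le M$ and $A\not\le M$. If it is abelian, then $M/B$ is a complement to it, and $a(K)/a(M)=|A/B|=m$. Complements are parametrised by derivations, so this factor has at most $m^{3n/2+1}$ of them.

If $A/B$ is nonabelian, the primitive group $K/\operatorname{core}(M)$ has at most two minimal normal subgroups, and its socle has trivial centraliser. So $\operatorname{core}(M)$ is the intersection of the centralisers of at most two nonabelian factors of our series. There are $O(n^4)$ possible cores, and (F4) applies to each. ∎

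We need a simple counting principle. Give each maximal step $K>M$ a positive *cost*, and give a chain the product of its costs. Suppose that, for every $K$ considered, the reciprocals of the costs of the steps from $K$ sum to at most $1/2$. Then the reciprocal costs of all unrefinable chains from a fixed top group sum to at most 2. Hence

$$\text{at most $2C$ of these chains have cost at most $C$.}\tag{2}$$

**Proposition 3.3.** *There are $q^{O(n^2)}$ strictly descending chains of homogeneous subgroups of $\Gamma\mathrm L_n(q)$.*

*Proof.* First consider irreducible subgroups. Splitting along the linear part and applying Lemma 3.1 shows that every chain of them has weight $O(n\log q)$.

Give a maximal step the cost $|K:M|^c\,2^{cn\,w(K,M)}$. By Lemma 3.2, the hypothesis of (2) holds for a large absolute $c$. Every unrefinable chain of irreducible groups from $\Gamma\mathrm L(V)$ has cost $q^{O(n^2)}$, so there are $q^{O(n^2)}$ such chains. Each has at most $2|\Gamma\mathrm L(V)|$ subchains, and every irreducible chain is one of these subchains.

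A homogeneous chain consists of an irreducible part followed by a reducible part. For the largest reducible member we have $V\cong V_0^t$ with $t\ge2$. After a change of basis, the reducible part is therefore a homogeneous chain in the diagonally embedded $\Gamma\mathrm L_{n/t}(q)$. So the number $h(n)$ of homogeneous chains satisfies

$$h(n)\le q^{O(n^2)}\Bigl(1+\sum_{t\mid n,\ t\ge2}h(n/t)\Bigr).$$

Induction gives $h(n)\le q^{O(n^2)}$. ∎

## 4. Proof of Theorem C

### Functions on subgroups

For subgroups $H,K$ of a finite group $G$, let $e_H(K)$ be 1 if $K\le H$ and 0 otherwise. The $e_H$ form a basis of the rational-valued functions on subgroups, and $e_He_L=e_{H\cap L}$. The indicator function of $\{G\}$ is

$$\delta_G=\sum_H\mu(H,G)e_H.$$

For $F=\sum c_He_H$, put $\|F\|_m=\sum_{|G:H|\le m}|c_H|$. Then $\|FF'\|_m\le\|F\|_m\|F'\|_m$. Theorem C asserts that $\|\delta_X\|_m\le m^{O(1)}$. We may assume that $m$ is an integer with $m\ge2$.

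For a family $\mathcal F$ of subgroups with $G\in\mathcal F$, put

$$g_{\mathcal F}=\sum_{L\in\mathcal F}\mu_{\mathcal F}(L,G)e_L,$$

where $\mu_{\mathcal F}$ is the Möbius function of the poset $\mathcal F$. This function agrees with $\delta_G$ on $\mathcal F$. Therefore

$$F(G)=1\ \text{ and }\ F=0\text{ outside }\mathcal F\quad\Longrightarrow\quad\delta_G=F\,g_{\mathcal F}.\tag{3}$$

Hall's formula expresses a Möbius number as an alternating count of chains. So $\|g_{\mathcal F}\|_m$ is at most the number of chains in $\mathcal F$ that start at $G$ and whose members have index at most $m$.

The next lemma is a form of the induction technique of Gross and Kovács [GK].

**Lemma 4.1.** *Let $P\le Y\le G$ and $k=|G:Y|$. There is a list $\mathcal Q(P)$ of $|Y:P|^{k-1}$ subgroups $Q\le G$, each with $Q\cap Y\le P$, such that*

$$e_P(K\cap Y)=\sum_{Q\in\mathcal Q(P)}e_Q(K)\qquad\text{whenever }YK=G.$$

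*Proof.* Consider the sets of right cosets of $P$ that contain $P$ and map bijectively to the right cosets of $Y$. List their setwise stabilisers.

A subgroup $K$ with $YK=G$ is transitive on the cosets of $Y$. So the only such set that $K$ can preserve is the $K$-orbit of the coset $P$. This orbit is such a set exactly when $K\cap Y\le P$. ∎

### Reductions

Let $T$ be the socle of $X$. Alternating socles are covered by [CL], and finitely many groups may be ignored. So assume that $T$ is of Lie type.

Let $Y$ be the intersection of $X$ with the group generated by the inner, diagonal and field automorphisms. It is normal of index at most 6. Let $\chi$ be the indicator of the condition $YK=X$. This function is inflated from $X/Y$, so $\|\chi\|_m=O(1)$. By Lemma 4.1,

$$\delta_X=\chi\sum_{P\le Y}\mu(P,Y)\sum_{Q\in\mathcal Q(P)}e_Q.$$

Since $|X:Q|\ge|Y:P|$, it follows that $\|\delta_X\|_m=O(m^5\|\delta_Y\|_m)$. We may therefore assume $X=Y$.

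Now $X\le \mathrm{P\Gamma L}(V)$ for a space $V=\mathbb F_q^n$ on which $T$ is irreducible. For classical $T$ take the natural module, treating odd-dimensional orthogonal groups in characteristic 2 as symplectic. For exceptional $T$ take a minimal module, so that $n\le248$. Here $q$ always denotes the size of the field of $V$.

We use two standard facts [KL, Chapters 2 and 5]. Every proper subgroup of $T$ has index at least $q^{\varepsilon n}$, for an absolute $\varepsilon>0$. Also, $X/T$ has a normal subgroup that is cyclic or a four-group, with cyclic quotient.

Every subgroup of $X/T$ has this same structure. It needs at most three generators and has at most three complemented chief factors of any given order. So it has at most $3j^3$ maximal subgroups of index $j$. Apply (2) with cost $|K:M|^7$ and pass to subchains. This gives:

$$\text{$X/T$ has $m^{O(1)}$ chains of subgroups of index at most $m$.}\tag{4}$$

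If $m<q^{\varepsilon n}$, every subgroup of $X$ of index at most $m$ contains $T$, and (4) proves the theorem. Assume from now on that $m\ge q^{\varepsilon n}$.

### A function supported on homogeneous subgroups

Call a subgroup of $X$ homogeneous if its preimage in $\Gamma\mathrm L(V)$ is. Let $\mathcal F$ be the family of homogeneous subgroups of $X$.

For $K\le X$, let $\mu_K$ be the Möbius function of the lattice of $K$-invariant subspaces. Put

$$\alpha(K)=\mu_K(0,V),\qquad\beta(K)=\frac1n\sum_U\mu_K(0,U)\dim U,$$

where $U$ runs over that lattice. Since $X$ is irreducible, $\alpha(X)=\beta(X)=-1$.

We claim that $\alpha\beta$ vanishes outside $\mathcal F$. If $V$ is not semisimple for $K$, it is not a join of atoms, so $\alpha(K)=0$. If $V$ is semisimple but not homogeneous, write $V=V_1\oplus V_2$ with nonzero summands having no common composition factor. The lattice is then a direct product, and

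$$n\beta(K)=\sum_{U_1\le V_1,\ U_2\le V_2}\mu_K(0,U_1)\mu_K(0,U_2)(\dim U_1+\dim U_2)=0,$$

because $\sum_{U_i\le V_i}\mu_K(0,U_i)=0$ for $i=1,2$. This proves the claim, and (3) gives $\delta_X=\alpha\beta g_{\mathcal F}$.

Let $\varphi(m)$ be the number of flags of nonzero subspaces, including the empty flag, whose stabiliser in $X$ has index at most $m$. By Hall's formula, $\alpha$ and $\beta$ are sums over flags of the functions $e_{\operatorname{Stab}(\text{flag})}$, with coefficients of absolute value at most 1. Hence

$$\|\delta_X\|_m\le\varphi(m)^2\,\|g_{\mathcal F}\|_m.\tag{5}$$

There are at most $2^nq^{n^2}$ flags in all. By Proposition 3.3, the right side of (5) is $q^{O(n^2)}$. This is $m^{O(1)}$ if $n$ is bounded, or if $m\ge q^{n^2/100}$.

### The remaining range

It remains to bound both factors in (5) when $T$ is classical, $n$ is large, and

$$q^{\varepsilon n}\le m<q^{n^2/100}.$$

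*Flags.* Let $\Omega\le\mathrm{GL}(V)$ be the quasisimple group covering $T$. We first show that an independent $j$-tuple of vectors, with $1\le j\le n/10$, has at least $q^{3jn/4}$ images under $\Omega$.

This is clear for $\mathrm{SL}(V)$. If there is a form, use Witt's lemma and choose the images successively. A valid next image may be altered by any singular vector orthogonal to it and to the earlier images, provided independence is preserved. A space of dimension $D$ has at least $q^{D-2}$ singular vectors. So there are at least $q^{0.9n-2}-q^{0.1n}\ge q^{0.8n}$ choices at each step. Since $\Omega$ has index at most $4q$ in the isometry group, the bound follows.

Let $U$ have dimension $k$ with $1\le k\le n/2$, and put $j=\min(k,\lfloor n/10\rfloor)$. Each image of $U$ contains at most $q^{jn/2}$ tuples of length $j$. So $U$ has at least $q^{jn/4}$ images. If it has at most $m$ images, then $j<n/25$. Hence $j=k$ and $q^{kn}\le m^4$.

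The same holds for subspaces of codimension $k\le n/2$, by passing to annihilators or perpendicular spaces. Taking $k$ maximal with $q^{kn}\le m^4$, we obtain

$$\varphi(m)\le2(2^kq^{kn})^2\le m^{O(1)}.$$

*Homogeneous chains.* A reducible homogeneous subgroup has order at most $q^{n^2/4+1}$, while $|T|\ge q^{n^2/2-n}$. So its index exceeds $m$.

For large $n$, consider an almost simple classical group within $\mathrm{P\Gamma L}(V)$. An irreducible maximal subgroup not containing the socle has index at least $q^{n^2/5}$. The only exceptions are the normalisers of $\Omega_n^\pm(q)$ when the socle is $\mathrm{Sp}_n(q)$ with $q$ even. This follows from [Li] and the orders in [KL, Tables 3.5.A–F].

Let $L\in\mathcal F$ have index at most $m$. Apply this statement in $LT$, and in the exceptional case apply it again in the orthogonal group. Either $L\ge T$, or we are in the exceptional case and

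$$\Omega_0\le L\le N_X(\Omega_0)\qquad\text{for some }\Omega_0=\Omega_n^\pm(q).$$

There are at most $q^n$ possible groups $\Omega_0$, one for each quadratic form polarising to the symplectic form. Only one can occur in a given chain. The group $N_X(\Omega_0)/\Omega_0$ is metacyclic of order at most $2f$, so it has $(2f)^{O(1)}$ chains by the argument for (4). Together with (4), this gives

$$\|g_{\mathcal F}\|_m\le m^{O(1)}q^n(2f)^{O(1)}\le m^{O(1)}.$$

Now (5) proves Theorem C, and Corollary D follows by [Lu]. ∎

## 5. Proof of Theorem B

Green's relations, Rees coordinates, the sets $U_J$, the digraphs and their groups are all computable from the table in polynomial time. The proof of Theorem A is constructive once an optimal solution of (1) is known. Its idempotent part is already a polynomial-time algorithm. So it suffices to prove the following and try $d=0,1,\dots,\lfloor\log|G|\rfloor$.

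**Theorem 5.1.** *Given the table of a group $G$, subgroups $H_1,\dots,H_\nu$ and an integer $d\ge0$, one can find a solution of (1), or decide that none exists, in time polynomial in $|G|+\nu+d$.*

As in [LT], we lift along a chief series. The first step is a version of Gaschütz's lemma [Ga] for conjugates.

**Lemma 5.2.** *Suppose (1) has a solution, $N\trianglelefteq G$, and $(g_i;x_j)$ is a solution modulo $N$. Then $(g_iu_i;x_jv_j)$ is a solution for some $u_i,v_j\in N$.*

*Proof.* By Möbius inversion, the number of successful choices is

$$\sum_{K:\,KN=G}\mu(K,G)\,|K\cap N|^d\prod_i\#\{y\in g_iN:H_i^y\le K\}.$$

Right multiplication by $K$ preserves $\{y:H_i^y\le K\}$ and is transitive on the cosets of $N$. So the sum does not depend on the chosen solution modulo $N$. It is positive for the image of a genuine solution. ∎

The next proposition is where Theorem C is used.

**Proposition 5.3.** *Let $N$ be a nonabelian minimal normal subgroup of $G$. One can compute in polynomial time a family $\mathcal H$ of subgroups such that, on all $K$ with $KN=G$, the function $\delta_G$ agrees with a linear combination of the $e_H$ with $H\in\mathcal H$.*

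*Proof.* Write $N=T_1\times\dots\times T_k$ with the $T_i$ simple, and put $T=T_1$ and $Y=N_G(T)$. Let $\pi:Y\to\operatorname{Aut}(T)$ be the conjugation action. Its image $X$ is almost simple.

Simple groups are 2-generated. So $|\operatorname{Aut}T|\le|T|^2$, and all isomorphisms from $T$ to a given group can be listed in polynomial time.

*Step 1: list the subgroups $P\le X$ with $\mu(P,X)\ne0$.* By Theorem C there are $|X|^{O(1)}$ of them. Maximal subgroups of almost simple groups are 6-generated [BLS], so the maximal subgroups of $X$ can be listed.

Suppose $P\le M$, with $M$ maximal and $\mu(P,X)\ne0$. The coefficient of $e_P$ in $\delta_Xe_M=0$ gives $\sum_{L\cap M=P}\mu(L,X)=0$. So $P=L\cap M$ for some $L>P$ with $\mu(L,X)\ne0$.

We can therefore work in decreasing order of size. The candidates are the intersections of listed subgroups with maximal subgroups. Their Möbius numbers are computed by the defining recursion, and those with value zero are discarded.

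*Step 2: list the family*

$$\mathcal F=\{K\le G:\ KN=G,\ \pi(K\cap Y)=X\}.$$

Let $K\in\mathcal F$ and $D=K\cap N$. Then $\pi(D)$ is normal in $X$, and $K$ is transitive on the factors $T_i$. So $D$ is either subdirect in $N$ or trivial.

If $D$ is subdirect, then by Scott's lemma it is a product of full diagonal subgroups over the blocks of a $G$-invariant partition of the factors. The partition is determined by the block containing $T_1$. So there are at most $2^k|\operatorname{Aut}T|^k\le|N|^3$ candidates for $D$, and they can be listed. Such a $D$ is self-normalising in $N$, so $K=N_G(D)$.

If $D=1$, then $Y=(K\cap Y)\ltimes N$. Let $\theta:Y\to X$ be the epimorphism that is trivial on $N$ and agrees with $\pi$ on $K\cap Y$. Fix a chief series of $Y$, and let $A/B$ be its factor with $\theta(B)=1\ne\theta(A)$. Then $\theta$ induces an isomorphism $A/B\to T$. This isomorphism determines $\theta$ through the conjugation action of $Y$ on $A/B$. So there are at most $|T|^2\log|G|$ candidates for $\theta$, and they can be listed.

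The subgroup

$$P_\theta=\{y\in Y:\theta(y)=\pi(y)\}=(K\cap Y)\,T_2\cdots T_k$$

has index $|T|$ in $Y$, so candidates giving another index may be discarded. By Lemma 4.1, $K$ lies in one of the $|T|^{k-1}$ groups $Q\in\mathcal Q(P_\theta)$. The group $Q\cap N$ lies in $P_\theta$, so it projects trivially to $T_1$. By transitivity it projects trivially to every factor. Hence $Q\cap N=1$ and $K=Q$.

Testing the candidates from both cases gives $\mathcal F$.

*Step 3: combine the lists.* If $KN=G$, the argument for (3) and Lemma 4.1 give

$$\delta_G(K)=\delta_X(\pi(K\cap Y))\,g_{\mathcal F}(K)=\sum_{P\le X}\ \sum_{Q\in\mathcal Q(\pi^{-1}P)}\ \sum_{L\in\mathcal F}\mu(P,X)\,\mu_{\mathcal F}(L,G)\,e_{Q\cap L}(K).$$

Each list $\mathcal Q(\pi^{-1}P)$ has at most $|X|^k\le|N|^2$ members. Let $\mathcal H$ consist of the groups $Q\cap L$ arising from the subgroups $P$ of Step 1. ∎

**Proof of Theorem 5.1.** Start with the trivial quotient of $G$ and work down a chief series. By Lemma 5.2, it suffices to solve the following problem. We are given a minimal normal subgroup $N$ and a solution $(g_i;x_j)$ modulo $N$. We must find a successful vector $(u_i;v_j)\in N^{\nu+d}$ if one exists.

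*Case 1: $N$ is abelian.* We adapt an argument of Lucchini and Menegazzo [LM]. Let $K=\langle H_i^{g_i},x_j\rangle$. If $K=G$ we are done. Otherwise $K$ is a complement to $N$, and the complements are the groups $\{y\,\partial(y):y\in K\}$ with $\partial\in Z^1(K,N)$.

A vector $(u_i;v_j)$ fails exactly when the modified generators lie in a complement. This means that some $\partial$ satisfies

$$\partial(h)=[h,u_i]\quad(h\in H_i^{g_i}),\qquad\partial(x_j)=v_j$$

for all $i,j$. These conditions are linear in $(\partial,u_i,v_j)$, so the failing vectors form a subgroup of $N^{\nu+d}$. If this subgroup is proper, it omits a vector with just one nonidentity coordinate. Test all such vectors.

*Case 2: $N$ is nonabelian.* We use the rank-based form of dynamic programming from [BCKN]. Compute $\mathcal H$ by Proposition 5.3, and put

$$\mathbf e(K)=(e_H(K))_{H\in\mathcal H}\in\mathbb Q^{\mathcal H}.$$

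Then $\mathbf e(\langle K,B\rangle)$ is the coordinatewise product of $\mathbf e(K)$ and $\mathbf e(B)$.

Each of the $\nu+d$ positions offers at most $|N|$ subgroups, namely the groups $H_i^{g_iu}$ or $\langle x_jv\rangle$. Assign to a partial choice the vector $\mathbf e$ of the subgroup it generates. After each position, keep at most $|\mathcal H|$ partial choices whose vectors span the vectors of all partial choices.

To advance, extend each retained choice in every possible way and select a basis by Gaussian elimination. Coordinatewise multiplication by a fixed vector is linear, so the spanning property is preserved.

Every complete choice generates a subgroup $K$ with $KN=G$. For these subgroups, $\delta_G(K)$ is a fixed linear function of $\mathbf e(K)$. If it is nonzero for some complete choice, it is therefore nonzero for a retained one. Test the retained choices.

Both cases take polynomial time, and a chief series has at most $\log|G|$ factors. This proves Theorem 5.1 and Theorem B. ∎
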